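# The smallest eigenvalue of a sample covariance matrix under a second moment assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the smallest eigenvalue of a real sample covariance matrix for every entry distribution with mean zero and variance one. Asymptotically, this eigenvalue is the sum of a deterministic centering, a Tracy–Widom variable, and an independent Gaussian variable with explicit variance. Bao, Lee and Xu proved such a result for symmetric, absolutely continuous laws with a precise power tail. We remove all of these assumptions and identify the centering to the precision of the fluctuations. As a consequence, the Tracy–Widom law holds under some normalization if and only if $x^{8/3}\mathbb P(|\xi|>x)\to0$. It holds under the classical normalization if and only if $x^{10/3}\mathbb P(|\xi|>x)\to0$.

## 1. Introduction

Let $\xi$ be a real random variable, not depending on $N$, with $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$. Let $Y=N^{-1/2}(\xi_{i\mu})$ be an $M\times N$ matrix built from independent copies of $\xi$. We assume $c=M/N\to c_\infty\in(0,1)$; the case $c_\infty>1$ follows by transposition. Let $\lambda_1\le\dots\le\lambda_M$ be the eigenvalues of $YY^\top$, and put
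$$s_*=1-\sqrt c,\qquad \lambda_-=s_*^2,\qquad \rho_N=c^{-1/6}s_*^{4/3}N^{-2/3}.$$
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, so that $\mathfrak a_1$ has the law $\mathrm{TW}_1$.

### 1.1 Known results

Bai and Yin [BY] proved $\lambda_1-\lambda_-\to0$ under a fourth moment assumption. Tikhomirov [T] showed that the second moment suffices. The convergence $(\lambda_--\lambda_1)/\rho_N\Rightarrow \mathrm{TW}_1$ was proved for light tails by Feldheim and Sodin [FS] and by Pillai and Yin [PY]. For the *largest* eigenvalue, the Tracy–Widom law holds if and only if $x^4\mathbb P(|\xi|>x)\to0$ (Ding and Yang [DY1], following Lee and Yin [LY]).

To my knowledge, the best result on the fluctuations of $\lambda_1$ for heavy tails is that of Bao, Lee and Xu [BLX]. They assume that $\xi$ is symmetric, is absolutely continuous with positive density at $0$, and satisfies $\mathbb P(|\xi|>x)=Lx^{-\alpha}+O(x^{-\alpha-\varrho})$ with $2<\alpha<4$ and $\varrho>0$. They obtain a Tracy–Widom limit for $\alpha>8/3$, a Gaussian limit for $\alpha<8/3$, and a convolution of the two for $\alpha=8/3$. Their centering is identified up to $o(N^{1-\alpha/2})$. For $\alpha<10/3$ this is coarser than the fluctuations, and they leave its refinement open.

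A related transition for sample correlation matrices is studied in [LPZZ]. Edge universality for deformed rectangular matrices is proved at the right edge in [DY2, HHB].

### 1.2 New results

Put $n=\sqrt{MN}$ and
$$\varphi(x)=\frac{x^2}{n+x^2},\qquad \sigma_N^2=\lambda_-^2\,\mathbb E\varphi(\xi)^2,\qquad d_N=\mathbb E[\xi^2\varphi(\xi)].$$
Then $d_N\to0$ and $C^{-1}N^{-2}\le\sigma_N^2\le d_N/n$. Moreover, $N\sigma_N\to\infty$ if $\mathbb E\xi^4=\infty$.

For an $M\times N$ matrix $X$, and with $I=[c,1]$, define
$$q_X(\omega)=\frac1N\operatorname{Tr}\frac{XX^\top}{\omega+XX^\top},\qquad 
\Phi_t(\omega,q)=\frac{(\omega-t(c-q))(t(1-q)-\omega)}{\omega},\qquad 
\mathcal E_t(X)=\max_{\omega\in I}\Phi_t(\omega,q_X(\omega)).$$

Fix any sufficiently large constant $T$, depending on $c_\infty$ and the law of $\xi$. Set $\beta=\xi$ if $|\xi|>T$, and $\beta=\mathbb E[\xi\mid|\xi|\le T]$ otherwise. Then $\mathbb E\beta=0$, and $\tau=\mathbb E\beta^2$ tends to $0$ as $T\to\infty$. Let $B=N^{-1/2}(\beta_{i\mu})$, which is a function of $Y$. The **random edge** is
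$$\mathcal E_N=\mathcal E_{1-\tau}(B).$$

For $\omega\in I$, let $w_j$ be copies of $\beta^2/(N\omega)$. Consider the distributional equations
$$\mathsf a\overset d=\Big(1+\sum_{j=1}^Nw_j\mathsf b_j\Big)^{-1},\qquad \mathsf b\overset d=\Big(1+\sum_{j=1}^Mw_j\mathsf a_j\Big)^{-1},\tag{1.1}$$
where $\mathsf a_j,\mathsf b_j$ are copies of $\mathsf a,\mathsf b$, and all variables on the right are independent. We show in §6 that (1.1) has a unique solution with values in $[0,1]$, and that iteration converges to it geometrically. The **deterministic centering** is
$$\Lambda_N=\max_{\omega\in I}\Phi_{1-\tau}(\omega,q_*(\omega)),\qquad q_*(\omega)=c(1-\mathbb E\mathsf a).$$

The following results assume only $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$.

**Theorem 1.** *Let $\mathsf Z$ be a standard Gaussian independent of $\mathfrak a_1$. Then*
$$\sup_{x\in\mathbb R}\big|\mathbb P(\lambda_1\le x)-\mathbb P(\Lambda_N-\rho_N\mathfrak a_1+\sigma_N\mathsf Z\le x)\big|\to0.\tag{1.2}$$
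*Moreover,*
$$\Lambda_N=\lambda_-(1-d_N)+O(d_N^2+N^{-1}).\tag{1.3}$$

**Theorem 2.** *(a) For every fixed $k$,*
$$\big(\rho_N^{-1}(\mathcal E_N-\lambda_j)\big)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}.$$
*This vector is asymptotically independent of $\mathcal Z_N=(\mathcal E_N-\Lambda_N)/(\rho_N+\sigma_N)$.*

*(b) We have*
$$\mathcal E_N=\Lambda_N+\frac{\lambda_-}{n}\sum_{i,\mu}\big(\varphi(\xi_{i\mu})-\mathbb E\varphi(\xi)\big)+o_{\mathbb P}(\sigma_N)+O_{\mathbb P}(N^{-1}).$$
*In particular, $(\mathcal E_N-\Lambda_N)/\sigma_N\Rightarrow\mathsf Z$ if $\mathbb E\xi^4=\infty$.*

By (a), the gaps between the smallest eigenvalues have the Airy$_1$ limit for every law of finite variance.

**Corollary 3.**

1. *There are $a_N\in\mathbb R$ and $b_N>0$ with $(a_N-\lambda_1)/b_N\Rightarrow\mathrm{TW}_1$ if and only if $x^{8/3}\mathbb P(|\xi|>x)\to0$. In that case one can take*
$$b_N=\rho_N,\qquad a_N=\lambda_-(1-d_N)=\lambda_-\,\mathbb E\frac{\xi^2}{1+\xi^2/\sqrt{MN}}.$$
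2. *$(\lambda_--\lambda_1)/\rho_N\Rightarrow\mathrm{TW}_1$ if and only if $x^{10/3}\mathbb P(|\xi|>x)\to0$.*
3. *Some affine normalization of $\lambda_1$ converges in law to $\mathsf Z$ if and only if $N^{2/3}\sigma_N\to\infty$. In that case $(\lambda_1-\Lambda_N)/\sigma_N\Rightarrow\mathsf Z$.*

**Remark (power tails).** If $\mathbb P(|\xi|>x)\sim Lx^{-\alpha}$ with $2<\alpha<4$, Beta integrals give
$$\sigma_N^2\sim\lambda_-^2L\,\Gamma(1+\tfrac\alpha2)\Gamma(2-\tfrac\alpha2)\,n^{-\alpha/2},\qquad d_N\sim-L\,\Gamma(1+\tfrac\alpha2)\Gamma(1-\tfrac\alpha2)\,n^{1-\alpha/2}.$$
This recovers the three regimes of [BLX]. If their tail constant is read as that of $|\xi|$, our shift agrees with theirs, while the variance printed in their arXiv version has an extra factor $c$. As a check on our constant, one huge entry effectively deletes a row and a column. This moves the edge to $(\sqrt{N-1}-\sqrt{M-1})^2/N=\lambda_-(1+n^{-1})+O(N^{-2})$, in agreement with Theorem 2(b).

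### 1.3 Method

Near the lower edge, the deterministic approximation of the resolvent of $X+\text{noise}$ is bounded regardless of $\|X\|$; see (3.3). This gives resolvent bounds that are uniform in the size of the large entries (§3), and then rigidity (§4). A maximum principle turns rigidity into Airy statistics when the noise is Gaussian (§5). We analyse the random edge in §6 and remove the Gaussian component in §7.

Several ideas come from earlier work:

- the splitting into small and large entries, from [ALY, BLX];
- the random edge, from [HLY, BLX], and the function $\Phi_t$, from [VLM];
- the coupling of Dyson Brownian motions, from [BEYY, LaY];
- the Bernoulli interpolation, from [KY];
- the regularized eigenvalues, from [LLM].

Recursions like (1.1) are standard for heavy-tailed matrices; see [BCC].

## 2. Conventions and quoted results

An event holds *with overwhelming probability* (w.o.p.) if its probability is at least $1-N^{-D}$ for every $D$ and all large $N$. We write $x\prec y$ if $|x|\le N^\epsilon y$ w.o.p. for every $\epsilon>0$. For a matrix, $Q=O_\prec(y)$ means $\langle\mathbf x,Q\mathbf y\rangle\prec y$ for deterministic unit vectors $\mathbf x,\mathbf y$. These statements are uniform in all parameters that are not fixed.

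We first choose a small $\kappa>0$ depending on $c_\infty$, then a small $\delta_0>0$ depending on $\kappa$, and then a large $T$. In §3 and §4.1, $C$ depends only on $c_\infty$, and $C_\kappa$ may also depend on $\kappa$. Afterwards, the positive constants $C,c_1$ may depend on all fixed data. The matrix $W$ is $M\times N$ with independent $\mathcal N(0,1/N)$ entries.

**Theorem A** (He, Knowles and Rosenthal [HKR, Lemma 1.4 and Theorem 1.5]). *Let $H_0$ be an arbitrary deterministic real symmetric $N\times N$ matrix. Let $H$ be real symmetric, with independent centered upper-triangular entries satisfying $\mathbb E|\sqrt NH_{ab}|^p\le C_p$ for all $p$. Put $G=(H_0+H-z)^{-1}$ with $z=E+i\eta$, and*
$$\mathcal S(Q)=\mathbb E[HQH],\qquad \Pi(Q)=1+zQ+\mathcal S(Q)Q-H_0Q,$$
*where the expectation is taken with $Q$ held fixed. For $\eta>0$, the equation $\Pi(\mathsf M)=0$ has a unique solution with $\operatorname{Im}\mathsf M\ge0$.*

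*Let $|E|\le\epsilon^{-1}$ and $N^{-1+\epsilon}\le\eta\le\epsilon^{-1}$. Suppose that $\|\mathsf M\|=O(1)$ and $G-\mathsf M=O_\prec(\phi)$ for a deterministic $\phi\in[N^{-1},N^{\epsilon/10}]$. Put $\zeta^2=(\|\operatorname{Im}\mathsf M\|+\phi+\eta)/(N\eta)$. Then, for deterministic $Q$ of bounded norm,*
$$\Pi(G)=O_\prec\big((1+\phi)^3\zeta\big),\qquad N^{-1}\operatorname{Tr}Q\Pi(G)\prec(1+\phi)^6\zeta^2.$$

We apply this in dimension $M+N$.

**Theorem B** ([FS, Theorem I.2.2]). *For fixed $k$, $\big(\rho_N^{-1}(\lambda_--\lambda_j(WW^\top))\big)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}$.*

**Theorem C** (Bru [Br]). *Let the entries of $W(t)$ be independent Brownian motions of variance $t/N$. For $t>0$, the singular values of $X+W(t)$ are positive and distinct. For independent standard Brownian motions $\mathsf B_i$, they solve*
$$ds_i=\frac{d\mathsf B_i}{\sqrt N}+\Big[\frac1{2N}\sum_{j\ne i}\Big(\frac1{s_i-s_j}+\frac1{s_i+s_j}\Big)+\frac{1-c}{2s_i}\Big]dt.\tag{2.1}$$
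*From positive distinct initial data, (2.1) has a unique strong solution.*

We also use the Marchenko–Pastur theorem under finite variance [BS], and the concentration inequalities of McDiarmid and Talagrand [BLM]. We use the Efron–Stein inequality in the form $\operatorname{Var}F\le\sum_i\mathbb E(F-F_i)^2$, where $F_i$ does not depend on the $i$-th independent variable.

Two elementary facts will be used repeatedly.

**Rank bound.** By interlacing, a rank one change of $X$ changes $q_X(\omega)$ and $q_X'(\omega)$ by $O(1/N)$ for $\omega\in I$. Hence, if $X$ has independent rows,
$$\operatorname{Var}q_X(\omega)+\operatorname{Var}q_X'(\omega)\le \frac CN,\qquad q_X(1)\le \frac1N\mathbb E\operatorname{Tr}XX^\top+N^{-1/4}\quad\text{w.o.p.}\tag{2.2}$$

**Concavity.** Suppose $q_X(1)\le\delta_0$ and $|t-1|\le\delta_0$. Then $\omega\mapsto\Phi_t(\omega,q_X(\omega))$ is $O(\delta_0)$-close in $C^2(I)$ to $1+c-\omega-c/\omega$. It is therefore uniformly strongly concave, with an interior maximizer. The same holds with $\mathbb Eq_B$ in place of $q_X$, provided $\tau\le\delta_0$.

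## 3. The resolvent is bounded near the lower edge

Let $X$ be a deterministic $M\times N$ matrix. Let $A$ have independent centered entries with $\mathbb E|\sqrt NA_{i\mu}|^p\le C_p$ for all $p$, and put $S_{i\mu}=N\mathbb EA_{i\mu}^2$. Assume that, for some $t$,
$$q_X(1)\le\delta_0,\qquad|t-1|\le\delta_0,\qquad\big\|(S_{i\mu}-t)_{i,\mu}\big\|\le\delta_0\sqrt N.\tag{3.1}$$
No bound on $\|X\|$ is assumed.

Write $\widehat X=\begin{pmatrix}0&X\\X^\top&0\end{pmatrix}$, and let $J_1,J_2$ be the projections onto the two blocks. We use the notation of Theorem A with $H_0=\widehat X$ and $H=\widehat A$.

Let $\mathsf G$ denote either $G$ or $\mathsf M$. In both cases $\operatorname{Im}\mathsf G\ge0$ and $\|\mathsf G\|\le1/\eta$. Also, $\mathsf G$ is complex symmetric and continuous in $z$; for $\mathsf M$, both properties follow from uniqueness. Put $g=N^{-1}\operatorname{Tr}J_1\mathsf G$. Then
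$$N^{-1}\operatorname{Tr}J_2\mathsf G=g-(1-c)/z.$$
For $G$, this follows from the singular value decomposition. For $\mathsf M$, take the trace of $(J_1-J_2)\Pi(\mathsf M)=0$. The last two terms vanish, because $(J_1-J_2)\widehat A$ and $(J_1-J_2)\widehat X$ are antisymmetric, while $\mathsf M\widehat A\mathsf M$ and $\mathsf M$ are symmetric.

Define
$$u=-z-t\Big(g-\frac{1-c}z\Big),\qquad v=z+tg,\qquad R=R(z,g)=\begin{pmatrix}u&X\\X^\top&-v\end{pmatrix}^{-1}.$$
By the Schur complement formula,
$$P(z,g):=u\big(N^{-1}\operatorname{Tr}J_1R-g\big)=c-q_X(uv)-gu.\tag{3.2}$$
For $X=0$ and $t=1$, this is
$$P_0(z,g)=g^2+\big(z-(1-c)/z\big)g+c,$$
which has the double root $g=\sqrt c$ at $z=s_*$. At that point $(u,v)=(\sqrt c,1)$.

The Hermitian part of $(J_1-J_2)R^{-1}$ is $(\operatorname{Re}u)J_1+(\operatorname{Re}v)J_2$. Hence, for every $X$,
$$\|R\|\le1/\min(\operatorname{Re}u,\operatorname{Re}v)\qquad\text{if }\operatorname{Re}u,\operatorname{Re}v>0.\tag{3.3}$$

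Since $\mathcal S(\mathsf G)_{ab}=\delta_{ab}N^{-1}\sum_l\widehat S_{al}\mathsf G_{ll}+N^{-1}\widehat S_{ab}\mathsf G_{ba}$, the definition of $\Pi$ gives
$$\mathsf G-R=R(\Delta^d+\Delta^o)\mathsf G-R\,\Pi(\mathsf G).\tag{3.4}$$
Here $\Delta^o_{ab}=N^{-1}\widehat S_{ab}\mathsf G_{ba}$. The matrix $\Delta^d$ is diagonal, with $\Delta^d_{ii}=N^{-1}\sum_\mu(S_{i\mu}-t)\mathsf G_{\mu\mu}$ in the first block and the analogous entries in the second. By (3.1),
$$\|\Delta^d\|_{\rm HS}\le2\delta_0\max_a|\mathsf G_{aa}|.\tag{3.5}$$

Let $\mathbf S(\eta_0)=\{z:|E-s_*|\le\kappa,\ \eta_0\le\eta\le\kappa\}$. Write $\mathbf S=\mathbf S(N^{-1+\epsilon})$ for an arbitrary small fixed $\epsilon>0$.

**Proposition 4.** *Assume (3.1). On $\mathbf S$ we have $\|\mathsf M\|\le C$ and $G=O_\prec(1)$. Moreover, w.o.p. and simultaneously for all $z\in\mathbf S$, we have $\max_{a,b}|G_{ab}|\le C$, and $|g-\sqrt c|\le C\sqrt\kappa$ for both choices of $\mathsf G$.*

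*Proof.* **Step 1: a continuity argument.** Let $\mathcal U$ be the set of $(u,v)$ with $|u|,|v|\le3/\kappa$ such that either
$$\operatorname{Re}u,\ \operatorname{Re}v\ge\sqrt c/2\qquad\text{or}\qquad-\operatorname{Im}u,\ \operatorname{Im}v\ge\kappa.$$
On $\mathcal U$ we have $\|R\|\le1/\kappa$. Also, $uv$ stays away from $(-\infty,0]$, so $|q_X(uv)|\le C_\kappa\delta_0$.

Let $\mathcal V$ be a set of unit vectors containing the standard basis, and put $\Gamma=\sup_{\mathbf x,\mathbf y\in\mathcal V}|\mathsf G_{\mathbf{xy}}|$. Suppose that, at every $z\in\mathbf S(\eta_0)$,
$$(u,v)\in\mathcal U\ \text{ and }\ \Gamma\le1/\kappa\quad\Longrightarrow\quad\sup_{\mathbf x,\mathbf y\in\mathcal V}|(\mathsf G-R)_{\mathbf{xy}}|\le C_\kappa\delta_0.\tag{3.6}$$

The hypothesis of (3.6) holds automatically at $\eta=\kappa$. Wherever it holds, (3.2) gives $|P_0(z,g)|\le C_\kappa\delta_0\le\kappa$. Both roots of $P_0(z,\cdot)$ are within $C\sqrt\kappa$ of $\sqrt c$. Using (3.3), we get
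$$|g-\sqrt c|+|u-\sqrt c|+|v-1|\le C\sqrt\kappa,\qquad\Gamma\le2/\sqrt c+1.\tag{3.7}$$
These bounds imply the hypothesis of (3.6) in a neighbourhood of $z$. By continuity in $\eta$, (3.7) holds on all of $\mathbf S(\eta_0)$.

**Step 2: the matrix $\mathsf M$.** Let $\mathcal V$ consist of all unit vectors. We have $\Pi(\mathsf M)=0$ and $\|\Delta^o\|_{\rm HS}=O(N^{-1/2})\|\mathsf M\|$. So (3.4) and (3.5) imply (3.6), and the claims about $\mathsf M$ follow.

**Step 3: the matrix $G$.** Let $\mathcal V$ consist of the standard basis and two given unit vectors. Put $\phi=N^{\epsilon/10}$. Suppose that $G=O_\prec(\phi)$ on $\mathbf S(\eta_0)$ for some $\eta_0\ge N^{-1+\epsilon}$. Then Theorem A gives $\Pi(G)=O_\prec(N^{-3\epsilon/20})$.

For a deterministic unit vector $\mathbf x$, the vectors $\mathbf x^b=(\bar x_a\widehat S_{ab})_a$ are deterministic and bounded. The Ward identity $\|G\mathbf y\|^2=\operatorname{Im}G_{\mathbf{yy}}/\eta$ gives
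$$\langle\mathbf x,\Delta^oG\mathbf y\rangle=\frac1N\sum_bG_{b\mathbf x^b}G_{b\mathbf y}\prec\phi\sqrt{\frac{\phi}{N\eta}}\le N^{-3\epsilon/20}.$$

Apply these two bounds with $R^*\mathbf x$ in place of $\mathbf x$, for deterministic $(z,u,v)$ in a polynomially fine net of $\mathbf S(\eta_0)\times\mathcal U$. Since $\Pi(G)=(\widehat A+\mathcal S(G))G$, all Lipschitz constants involved are w.o.p. polynomial in $N$, independently of $X$. The bounds therefore hold simultaneously on $\mathbf S(\eta_0)\times\mathcal U$. In particular, they hold at the random point $(u,v)$ whenever it lies in $\mathcal U$.

Finally, (3.5) gives $\|\Delta^dG\mathbf y\|\le2\delta_0\Gamma^2$ for $\mathbf y\in\mathcal V$. Thus (3.6) holds w.o.p., and so does (3.7). In particular, $G=O_\prec(1)$ on $\mathbf S(\eta_0)$.

The Ward identity also gives $|\partial_\eta G_{\mathbf{xy}}|\le\Gamma/\eta$, so $\eta\Gamma$ is nondecreasing in $\eta$. Hence $G=O_\prec(\phi)$ on $\mathbf S(\eta_0/\phi)$. Starting from $\eta_0=\kappa$, we reach $\mathbf S$ in a bounded number of steps. ∎

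## 4. Local law and rigidity

### 4.1 The deterministic edge

Consider the complex polydisc
$$|z-s_*|\le4\kappa,\qquad|g-\sqrt c|\le\kappa^{1/3},\qquad|t-1|\le2\delta_0.$$
On it, $P$ is analytic, is real for real arguments, and equals $P_0+O(\delta_0)$. By Rouché's theorem and Weierstrass preparation,
$$P=U\cdot\big[(g-\mathsf p(z))^2-\mathsf D(z)\big].$$
Here $U,\mathsf p,\mathsf D$ are analytic, also in $t$. They lie within $C_\kappa\delta_0$ of $1$, $\mathsf p_0=-\frac12(z-\frac{1-c}z)$ and $\mathsf D_0=\mathsf p_0^2-c$, respectively.

We have $\mathsf D_0(s_*)=0$ and $\mathsf D_0'(s_*)=-2\sqrt c/s_*$. Hence $\mathsf D(z)=(e-z)\mathsf k(z)^2$, with $|e-s_*|\le C_\kappa\delta_0$. For real $t$, the number $e=e_t(X)$ is real, and $\mathsf k$ is positive on the real axis. For $|z-s_*|\le3\kappa$, the functions $\mathsf p,\mathsf k,\mathsf p',\mathsf k'$ are bounded by $C$, and $\operatorname{Re}\mathsf k\ge1/C$. By Cauchy's estimates, $e,\mathsf p,\mathsf k$ are Lipschitz in $t$ for $|t-1|\le\delta_0$, uniformly in $N$ and $X$.

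The two roots of $P(z,\cdot)$ are
$$m(z)=\mathsf p(z)-\mathsf k(z)\sqrt{e-z},\qquad\widetilde m(z)=\mathsf p(z)+\mathsf k(z)\sqrt{e-z},\tag{4.1}$$
with the principal square root. Put $\iota=|\operatorname{Im}\sqrt{e-z}|$. Since $\eta=2\iota\operatorname{Re}\sqrt{e-z}$, the ratio $\iota/\eta$ decreases in $\eta$, and $\eta\le C\sqrt\kappa\,\iota$. It follows that $\operatorname{Im}m\asymp\iota\asymp-\operatorname{Im}\widetilde m$.

**Lemma 5.** *We have $e^2=\mathcal E_t(X)$ and $\partial_te=-m(e)+\dfrac{1-c}{2e}$.*

*Proof.* Suppose $P(z,g)=0$, and put $\omega=uv$ and $q=q_X(\omega)$. From $gu=c-q$ and $u+v=t(1-c)/z$ we get
$$zu=\omega-t(c-q),\qquad zv=t(1-q)-\omega.\tag{4.2}$$
Hence $z^2=\Phi_t(\omega,q_X(\omega))$.

Near $(e,m(e))$, the real zero set of $P$ is a curve $z(g)$ with $z'(m(e))=0$. At that point $d\omega/dg=t(u-v)\neq0$, and $\omega$ is close to $\sqrt c$. So $\omega$ is a critical point of $\Phi_t(\cdot,q_X(\cdot))$ in $I$. By concavity it is the maximizer, which proves the first claim.

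Differentiating the maximum in $t$ and using (4.2) gives
$$2e\,\partial_te=\partial_t\Phi_t=e\Big(-\frac{c-q}u+\frac{1-q}v\Big).$$
Here $(c-q)/u=m(e)$ and $(1-q)/v=(e+u)/t=-m(e)+(1-c)/e$. ∎

### 4.2 The local law

**Lemma 6.** *Let $z\in\mathbf S$. Let $g$ be continuous on the vertical segment from $z$ to $E+i\kappa$. Suppose that $\operatorname{Im}g\ge0$, $|g-\sqrt c|\le\kappa^{1/3}$ and $|P(\cdot,g)|\le\delta$ on this segment. Then*
$$|g(z)-m(z)|\le \frac{C\delta}{\sqrt{|z-e|+\delta}}.$$

*Proof.* At each point $z'$ of the segment, $|g-m||g-\widetilde m|\le2\delta$ and $|m-\widetilde m|\asymp|z'-e|^{1/2}$. If $\delta\ge c_1|z-e|$, this gives $|g-m|\le C\sqrt\delta$ at $z$.

Suppose instead that $\delta<c_1|z-e|$, with $c_1$ small. Then $g(z')$ is within $C\delta|z'-e|^{-1/2}$ of exactly one root, and by continuity it is the same root along the segment. At the top of the segment, $-\operatorname{Im}\widetilde m\asymp|z'-e|^{1/2}$ while $\operatorname{Im}g\ge0$. So that root is $m$. ∎

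From now on $g=N^{-1}\operatorname{Tr}J_1G$. If $s_1\le\dots\le s_M$ are the singular values of $X+A$, then
$$g(z)=\frac1{2N}\sum_j\Big(\frac1{s_j-z}-\frac1{s_j+z}\Big).$$

**Proposition 7.** *Assume (3.1) with $S_{i\mu}\equiv t$. Then $g-m\prec(N\eta)^{-1}$ on $\mathbf S$. Put $\Upsilon=(3\pi/(4\mathsf k(e)))^{2/3}$ and $\Omega=\{s_1\ge s_*-\kappa\}$. On $\Omega$,*
$$N^{2/3}(s_j-e)-\Upsilon j^{2/3}\prec j^{-1/3}\qquad(j\le N^{2/5}),\tag{4.3}$$
$$N^{2/3}(s_j-e)\ge c_1j^{2/3}\quad\text{w.o.p.}\qquad(j\ge N^\epsilon).\tag{4.4}$$
*If $A=\sqrt tW$, then $\Omega$ holds w.o.p.*

*Proof.* Now $\Delta^d=0$ and $\Delta^o=tN^{-1}(J_1\mathsf GJ_2+J_2\mathsf GJ_1)$. For $\mathsf G=\mathsf M$, (3.4) gives $\|\mathsf M-R\|\le C/N$, and hence $|P|\le C/N$. Lemma 6 then yields
$$\|\mathsf M-R(z,m)\|\le\frac C{N\eta},\qquad\|\operatorname{Im}\mathsf M\|\le C\Big(\iota+\frac1{N\eta}\Big).$$

Put $\phi_0=1$ and $\phi_{l+1}^2=(\iota+\phi_l)/(N\eta)$. Each $\phi_l$ is nonincreasing in $\eta$ and is at least $1/(N\eta)$. Suppose that $G-\mathsf M=O_\prec(\phi_l)$ on $\mathbf S$. This holds for $l=0$ by Proposition 4.

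The Ward identity gives $\Delta^oG=O_\prec(\phi_{l+1}^2)$. Theorem A, (3.4) and the net argument of §3 give
$$G-R(z,g)=O_\prec(\phi_{l+1}),\qquad P(z,g)\prec\phi_{l+1}^2.$$
By Lemma 6,
$$g-m\prec\frac{\phi_{l+1}^2}{|z-e|^{1/2}+\phi_{l+1}}\le\phi_{l+1}.$$
Since $R$ is Lipschitz in $g$, we conclude that $G-\mathsf M=O_\prec(\phi_{l+1})$.

By induction, $\phi_l\le CN^{2^{-l}}\big(\sqrt{\iota/(N\eta)}+1/(N\eta)\big)$. Since $l$ is arbitrary,
$$g-m\prec\min\Big\{\frac1{N\eta},\ \frac1{|z-e|^{1/2}}\Big(\frac\iota{N\eta}+\frac1{(N\eta)^2}\Big)\Big\}.\tag{4.5}$$

Take $\eta=N^{-2/3}$ and $s_*-\kappa\le E\le e-N^{-2/3+\epsilon}$. Then $\iota\le\eta/\sqrt{e-E}$, and (4.5) gives $N\eta\operatorname{Im}g\prec N^{-\epsilon/2}$, simultaneously in $E$. A singular value at $E$ would force $N\eta\operatorname{Im}g\ge1/2$. So w.o.p. there is no singular value in this interval.

Next we apply the standard Helffer–Sjöstrand passage from a local law to the counting function (see [BK]). It uses only the first bound in (4.5), the boundedness and analyticity of $m$, and the monotonicity of $\eta\operatorname{Im}g$. On $\Omega$ it gives
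$$\#\{j:s_j\le x\}-\frac{2N}\pi\int_e^x\mathsf k(y)\sqrt{y-e}\,dy\prec1\qquad(e\le x\le s_*+\kappa/2).$$

Let $\gamma_j$ be the value of $x$ at which the integral term equals $j$. Inverting, and using the absence of outliers for small $j$, we get $s_j-\gamma_j\prec N^{-2/3}j^{-1/3}$ for $j\le c_1N$. Also,
$$\gamma_j=e+\Upsilon(j/N)^{2/3}+O\big((j/N)^{4/3}\big).$$
This gives (4.3) and (4.4). For $j>c_1N$, use the monotonicity of $s_j$ in $j$.

Finally, let $A=\sqrt tW$. By (3.1), at most $2\sqrt{\delta_0}N$ singular values of $X$ exceed $\delta_0^{1/4}$. Let the columns of $O$ be an orthonormal basis of the orthogonal complement of the corresponding right singular vectors. There are $N'\ge(1-2\sqrt{\delta_0})N$ columns, and
$$s_1(X+A)\ge s_1((X+A)O)\ge\sqrt t\,s_1(WO)-\delta_0^{1/4}.$$
By [DS, Theorem II.13], $\mathbb P\big(s_1(WO)\le\sqrt{N'/N}-\sqrt c-x\big)\le \exp(-Nx^2/2)$. So $\Omega$ holds w.o.p. ∎

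## 5. Airy statistics for Gaussian noise

**Proposition 8.** *Fix $t$ with $|t-1|\le\delta_0/2$. Let $X=X_N$ be deterministic with $q_X(1)\le\delta_0$, and put $V=X+\sqrt tW$. Suppose that the spectral distribution of $VV^\top$ converges in probability to the same Marchenko–Pastur law as that of $WW^\top$. Then*
$$\big(\rho_N^{-1}(\mathcal E_t(X)-s_j(V)^2)\big)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}.$$

*Proof.* **Step 1: a reference matrix.** Along subsequences, $\mathsf p$, $\mathsf k$ and $e$ converge. By the local law and the hypothesis, the limit of $m$ is the same as for the pair $(X,t)=(0,1)$. By (4.1), this limit determines the branch point and the coefficient of the square root. Hence $e-s_*\to0$ and $\mathsf k(e)-\mathsf k_0\to0$, where $\mathsf k_0^2=2\sqrt c/s_*$.

For the pair $(0,t')$, scaling shows that the edge is $\sqrt{t'}s_*$ and the coefficient is $(t')^{-3/4}\mathsf k_0$. Choose $t'=1+o(1)$ so that this coefficient equals $\mathsf k(e)$ exactly.

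Let $K=\lfloor N^{1/20}\rfloor$, $L=K^4$ and $h=K^{2/3}$. For $\theta\in[0,K]$, let $x_j(\theta)=N^{2/3}(s_j-e)$. Here the singular values of $X+W(\cdot)$ and the edge are both evaluated at time $t-N^{-1/3}(K-\theta)$. Define $x_j'(\theta)$ in the same way from $(0,t')$. Couple the two processes by driving (2.1) with the same Brownian increments.

Proposition 7 holds simultaneously at all these times, by a fine time grid, the Brownian modulus of continuity, and Weyl's inequality. Over the time window, $\mathsf k(e)$ and $\Upsilon$ change by $O(KN^{-1/3})$. Since $KL\le N^{1/3}$, we may freeze $\Upsilon$ at its final value and obtain
$$|x_j-\Upsilon j^{2/3}|+|x_j'-\Upsilon j^{2/3}|\prec j^{-1/3}\qquad(j\le L).\tag{5.1}$$

**Step 2: the drift from distant particles.** Put $F(z)=g(z)-\frac1{2N}\sum_{j\le L}(s_j-z)^{-1}$. By (2.1) and Lemma 5, for $i\le K$,
$$dx_i=d\mathsf B_i+\Big(\frac12\sum_{j\le L,\,j\ne i}\frac1{x_i-x_j}+f_i\Big)d\theta,\qquad f_i=N^{1/3}\big(m(e)-F(s_i)\big)+O_\prec(hN^{-1/3}),$$
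where the Brownian motions have been rescaled.

Let $z_0=e+ihN^{-2/3}$. Using (4.4), the local law, (4.1) and (5.1), in this order, we have
$$\begin{aligned}
N^{1/3}\big(F(s_i)-F(z_0)\big)&\prec h\sum_{j>L}j^{-4/3}+hN^{-1/3}\le C/h,\\
N^{1/3}\big(g(z_0)-m(z_0)\big)&\prec1/h,\\
N^{1/3}\big(m(e)-m(z_0)\big)&=\mathsf k(e)\sqrt{-ih}+O(hN^{-1/3}),\\
\sum_{j\le L}\Big(\frac1{x_j-ih}-\frac1{\Upsilon j^{2/3}-ih}\Big)&\prec\sum_{j\ge1}\frac{j^{-1/3}}{j^{4/3}+h^2}\le C/h.
\end{aligned}$$
Freezing $\mathsf k(e)$ at its final value as well, we obtain
$$f_i=\mathsf k(e)\sqrt{-ih}+\frac12\sum_{j\le L}\frac1{\Upsilon j^{2/3}-ih}+O_\prec(1/h).$$
The main term is the same for both processes. Thus $f_i-f_i'\prec K^{-2/3}$.

**Step 3: the maximum principle.** The differences $y_j=x_j-x_j'$ are continuously differentiable. For $i\le K$,
$$\dot y_i=\sum_{j\le L,\,j\neq i}c_{ij}(y_j-y_i)+f_i-f_i',\qquad c_{ij}=\frac1{2(x_i-x_j)(x_i'-x_j')}>0.$$
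Put $\delta=N^\epsilon K^{-1/3}$. W.o.p., the following bounds hold at all times and for all $i\le K$:

- $|y_j|\le\delta$ for $K<j\le L$;
- $|f_i-f_i'|\le\delta K^{-1/3}$;
- $\sum_{K<j\le2K}c_{ij}\ge c_1K^{-1/3}$.

Let $\bar y=\max_{i\le K}|y_i|$, and evaluate the equation at an index attaining the maximum. At almost every time with $\bar y>\delta$, we get
$$\frac{d\bar y}{d\theta}\le-c_1K^{-1/3}(\bar y-\delta)+\delta K^{-1/3}.$$
Since $\bar y(0)\prec1$, it follows that $\bar y(K)\le C\delta+\exp(-c_1K^{2/3})\bar y(0)=o(1)$ w.o.p.

Under this coupling we therefore have, for $j\le k$,
$$s_j(V)-e_t(X)=\sqrt{t'}\,(s_j(W)-s_*)+o_{\mathbb P}(N^{-2/3}).$$
Theorem B and Lemma 5 complete the proof. ∎

## 6. The random edge: proofs of (1.3) and Theorem 2(b)

In this section $t=1-\tau$, $\Phi=\Phi_t$, $b=\beta/\sqrt N$ and $\bar q=\mathbb Eq_B$. All estimates are uniform in $\omega\in I$. We use
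$$\mathbb E\min(b^4,1)\le C\sigma_N^2\le Cd_N/N.\tag{6.1}$$
Put $\mathcal P=\omega(\omega+BB^\top)^{-1}$ and $\mathcal Q=\omega(\omega+B^\top B)^{-1}$. Then $\bar q=c(1-\mathbb E\mathcal P_{11})$.

### 6.1 The mean

For probability laws on $[0,1]$, define
$$\operatorname{dist}(\nu,\nu')=\sup_{x\ge0}\Big|\int\frac a{1+xa}\,(\nu-\nu')(da)\Big|.$$
The test functions are uniformly Lipschitz and determine the law. So this is a complete metric inducing weak convergence.

Let $\mathcal T_l\nu$ be the law of $(1+\sum_{j\le l}w_ja_j)^{-1}$, where the $a_j$ are independent with law $\nu$. At this random variable, the test function equals $(1+x+\sum_jw_ja_j)^{-1}$. Replace the $a_j$ one at a time, using
$$\frac1{y+wa}=\frac1y-\frac w{y^2}\cdot\frac a{1+(w/y)a}\qquad(y\ge1).$$
This shows that, for $l\le N$, the map $\mathcal T_l$ is a contraction with constant at most $N\mathbb Ew_1=\tau/\omega\le1/2$. Hence (1.1) has a unique solution, which depends continuously on $\omega$.

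**Lemma 9.** *The laws of $\mathcal P_{11}$ and $\mathcal Q_{11}$ are within distance $C\varepsilon_N$ of those of $\mathsf a$ and $\mathsf b$, where $\varepsilon_N=N^{-1}+\sqrt N\sigma_N^2$. In particular,*
$$\bar q-q_*=O(N^{-1})+o(\sigma_N).$$

*Proof.* By the contraction property, it suffices to show that the two laws solve (1.1) up to an error $C\varepsilon_N$. We treat $\mathcal P_{11}$. The proof for $\mathcal Q_{11}$ exchanges rows and columns.

Let $(b_\mu)$ be the first row of $B$, and let $\mathcal Q'$ be the matrix $\mathcal Q$ computed without this row. Then $\mathcal P_{11}=(1+D+D^{\rm off})^{-1}$, where
$$D=\omega^{-1}\sum_\mu b_\mu^2\mathcal Q'_{\mu\mu},\qquad D^{\rm off}=\omega^{-1}\sum_{\mu\ne\nu}b_\mu b_\nu\mathcal Q'_{\mu\nu}.$$
Both $D$ and $D+D^{\rm off}$ are nonnegative, and $\mathbb E(D^{\rm off})^2\le C/N$.

Let $f(y)=(1+x+y)^{-1}$, and condition on $\mathcal Q'$. Since $b_\mu$ and $b_\nu$ are independent and centered, we may replace $f'(D)$ in $\mathbb E[b_\mu b_\nu f'(D)]$ by its double difference with respect to setting $b_\mu=0$ and $b_\nu=0$. This double difference is at most $C\min(b_\mu^2,1)\min(b_\nu^2,1)$ in absolute value. Cauchy–Schwarz and (6.1) give
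$$|\mathbb E[b_\mu b_\nu f'(D)]|\le C\sigma_N^2/N.$$
Since $\sum_{\mu,\nu}|\mathcal Q'_{\mu\nu}|\le N^{3/2}$, Taylor's formula yields $|\mathbb Ef(D+D^{\rm off})-\mathbb Ef(D)|\le C\varepsilon_N$.

It remains to replace the $\mathcal Q'_{\mu\mu}$ in $D$ by independent copies of $\mathcal Q_{11}$. Let $\ell(\theta)=N\mathbb E(1-e^{-\theta w_1})$, so that $0\le\ell'\le1$. For a random vector $(a_\mu)\in[0,1]^N$ independent of $(w_\mu)$, put $\mathcal L=N^{-1}\sum_\mu\ell(\theta a_\mu)$. Then
$$\mathbb Ee^{-\theta\sum w_\mu a_\mu}=\mathbb E\prod_\mu\Big(1-\frac{\ell(\theta a_\mu)}N\Big)=e^{-\mathbb E\mathcal L}+O\Big(\frac{\theta^2}N+\operatorname{Var}\mathcal L\Big).$$

Deleting a row of $B$ changes $\mathcal Q$ or $\mathcal Q'$ by a positive matrix of trace at most $1$. So for $a_\mu=\mathcal Q'_{\mu\mu}$, Efron–Stein and exchangeability give
$$\operatorname{Var}\mathcal L\le\theta^2/N,\qquad\mathbb E\mathcal L=\mathbb E\ell(\theta\mathcal Q_{11})+O(\theta/N).$$
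The same estimates hold when the $a_\mu$ are independent copies of $\mathcal Q_{11}$. Integrating against $e^{-(1+x)\theta}d\theta$ shows that the replacement changes $\mathbb Ef(D)$ by $O(1/N)$. ∎

### 6.2 Proof of (1.3)

Let $\psi(x)=N\mathbb E\frac{xb^2}{1+xb^2}$, so that $0\le\psi'\le\tau$. Take $\mathsf a$ and $\mathsf b$ independent. By exchangeability in (1.1),
$$1-\mathbb E\mathsf a=N\,\mathbb E\frac{w_1\mathsf b_1\mathsf a'}{1+w_1\mathsf b_1\mathsf a'},\qquad\mathsf a'=\Big(1+\sum_{j=2}^Nw_j\mathsf b_j\Big)^{-1}.$$
Restoring the missing term changes $\mathsf a'$ by $O(1/N)$ in $L^1$. The same argument applies to $\mathsf b$. Hence
$$q_*=c\,\mathbb E\psi(\mathsf{ab}/\omega)+O(N^{-1}),\qquad1-\mathbb E\mathsf b=q_*+O(N^{-1}).$$
Define
$$r=r(\omega)=\frac{(c-q_*)(1-q_*)}{c\,\omega}=\frac{\mathbb E[\mathsf{ab}]}{\omega}+O(N^{-1})=\frac1\omega+O(\tau).$$

Efron–Stein and (6.1) give $\operatorname{Var}\mathsf a+\operatorname{Var}\mathsf b\le Cd_N$. For all $x\ge0$,
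$$|\psi(x)-\psi(r)-\psi'(r)(x-r)|=(x-r)^2\,N\mathbb E\frac{b^4}{(1+xb^2)(1+rb^2)^2}\le Cd_N(x-r)^2.$$
Therefore $q_*=c\psi(r)+O(d_N^2+N^{-1})$.

Put $d(r)=\mathbb E\frac{r\xi^4}{N+r\xi^2}$. Then $d(c^{-1/2})=d_N$ and $d(r)+|d'(r)|\le Cd_N$. Also, $\psi(r)=r(\tau-d(r))+O(1/N)$. Consequently,
$$Q:=q_*+tcr=cr(1-d(r))+O(d_N^2+N^{-1}).\tag{6.2}$$

Expanding both sides verifies the identity $\Phi(\omega,q_*)=(Q-c)(1-Q)/(cr)$. Inserting (6.2) gives
$$\begin{aligned}\Phi(\omega,q_*)&=1+c-\frac1r-cr-d(r)(1+c-2cr)+O(d_N^2+N^{-1})\\&=\lambda_-(1-d_N)-\frac{(1-\sqrt c\,r)^2}r+O\big(d_N|1-\sqrt c\,r|+d_N^2+N^{-1}\big).\end{aligned}\tag{6.3}$$
The continuous function $r(\omega)$ takes the value $c^{-1/2}$ on $I$. Maximizing (6.3) proves (1.3). ∎

### 6.3 Proof of Theorem 2(b)

Let $\bar\omega$ maximize $\Phi(\omega,\bar q(\omega))$. By (2.2), the derivative of $\Phi(\omega,q_B(\omega))$ at $\bar\omega$ is $O_{\mathbb P}(N^{-1/2})$. Strong concavity then gives $\mathcal E_N=\Phi(\bar\omega,q_B(\bar\omega))+O_{\mathbb P}(N^{-1})$. Expanding in $q$ and using Lemma 9, we get
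$$\mathcal E_N=\Lambda_N+\partial_q\Phi(\bar\omega,\bar q(\bar\omega))\,\big(q_B(\bar\omega)-\bar q(\bar\omega)\big)+o(\sigma_N)+O_{\mathbb P}(N^{-1}).\tag{6.4}$$

By (6.2), $q_*=c\tau r+o(1)$. Hence $r=r_0+o(1)$, where $r_0(\omega)$ is the smooth solution near $1/\omega$ of
$$\omega=1/r_0-\tau(1+c)+c\tau^2r_0.$$
By (6.3) and Lemma 9, $r_0(\bar\omega)=c^{-1/2}+o(1)$. So, at $\bar\omega$ and up to errors $o(1)$,
$$\bar q=\sqrt c\,\tau,\qquad\bar\omega=\sqrt c(1+\tau^2)-\tau(1+c),\qquad r_0'=-\frac1{c(1-\tau^2)},$$
$$\partial_q\Phi=\frac{t\,[t(1+c-2\bar q)-2\bar\omega]}{\bar\omega}=\frac{(1-\tau^2)\lambda_-}{\bar\omega}.$$
With $\Theta=-\bar\omega r_0'(\bar\omega)/r_0(\bar\omega)$, it follows that
$$\Theta\,\partial_q\Phi=\lambda_-/\sqrt c+o(1).\tag{6.5}$$

We now compute the effect of one entry. Let $B^y$ be $B$ with its $(1,1)$ entry replaced by $y$, and put $\mathsf h(y)=N(q_{B^y}(\omega)-q_{B^0}(\omega))$. Define
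$$\mathsf x(\omega)=\big((\omega+B^0B^{0\top})^{-1}B^0\big)_{11},\qquad\mathsf r(\omega)=\mathcal P_{11}(B^0)\,\mathcal Q_{11}(B^0)/\omega.$$
The determinant formula for a rank two perturbation of $\begin{pmatrix}\sqrt\omega&B^0\\B^{0\top}&-\sqrt\omega\end{pmatrix}$ gives
$$\frac{\det(\omega+B^yB^{y\top})}{\det(\omega+B^0B^{0\top})}=(1+y\mathsf x)^2+y^2\mathsf r.$$
Applying $-\omega\partial_\omega\log$ to both sides, we obtain
$$\mathsf h(y)=-\omega\,\frac{2y\mathsf x'+y^2(2\mathsf x\mathsf x'+\mathsf r')}{1+2y\mathsf x+y^2(\mathsf x^2+\mathsf r)}.\tag{6.6}$$

With $B$ in place of $B^0$, the quantities $\mathsf x$ and $\mathsf x'$ are entries of matrices that have bounded norm and identically distributed entries. They are also Lipschitz in $B_{11}$. Hence $\mathbb E(\mathsf x^2+\mathsf x'^2)\le C/N$.

Next, apply Lemma 9 to the test functions $a$ and $a/(1+a)$. The second is strongly concave, and $\operatorname{Var}\mathsf a,\operatorname{Var}\mathsf b\to0$. It follows that $\mathcal P_{11}-\mathbb E\mathsf a$ and $\mathcal Q_{11}-\mathbb E\mathsf b$ tend to $0$ in $L^2$. These entries are Lipschitz in $B_{11}$, so $\mathsf r-r_0\to0$ in $L^2$, uniformly in $\omega$. Since $\mathsf r''$ and $r_0''$ are bounded, difference quotients show that $\mathsf r'-r_0'\to0$ in $L^2$ too. Thus, at $\bar\omega$,
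$$\varepsilon:=|\mathsf x|+|\mathsf x'|+|\mathsf r-r_0|+|\mathsf r'-r_0'|+|r_0-c^{-1/2}|\to0\quad\text{in }L^2.$$

At $\bar\omega$, for every real $y$,
$$|\mathsf h(y)-\Theta\varphi(\sqrt Ny)|\le C|y||\mathsf x'|+C\varepsilon\min(y^2,1).$$
If $\varepsilon$ is below a small constant, this follows from (6.6). Otherwise it follows from $\mathsf h(0)=0$, $\mathsf h'(0)=-2\omega\mathsf x'$ and $|\mathsf h|+|\mathsf h''|\le C$. The last bound comes from the rank bound and resolvent differentiation.

The entry $B_{11}$ is independent of $\mathsf x'$ and $\varepsilon$. Efron–Stein over all entries, together with (6.1), gives
$$\operatorname{Var}\Big(Nq_B(\bar\omega)-\Theta\sum_{i,\mu}\varphi(\beta_{i\mu})\Big)\le C+o(N^2\sigma_N^2).$$
Since $|\varphi(\beta)-\varphi(\xi)|\le C/N$, the same bound holds with $\xi_{i\mu}$ in place of $\beta_{i\mu}$. Combining this with (6.4), (6.5) and $n=\sqrt cN$ proves the expansion in Theorem 2(b).

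The centered sum in that expansion has variance $\sigma_N^2+O(N^{-2})$, and its independent summands are bounded by $1/n$. If $\mathbb E\xi^4=\infty$, then $1/n=o(\sigma_N)$, and Lindeberg's theorem gives the Gaussian limit. ∎

In particular, $\mathcal Z_N$ is tight, and $\mathcal E_N-\lambda_-\to0$ in probability.

## 7. Comparison: proofs of Theorem 2(a) and (1.2)

### 7.1 The interpolation

Write $\xi=\beta+\xi^\circ$, $\chi=\mathbf 1_{|\xi|>T}$ and $p=\mathbb E\chi$. Then $\chi$ is a function of $\beta$, and
$$|\xi^\circ|\le2T,\qquad\mathbb E[\xi^\circ\mid\beta]=0,\qquad\mathbb E[(\xi^\circ)^2\mid\beta]=(1-\tau)\frac{1-\chi}{1-p}.$$

We may assume $\tau\le\delta_0/8$. In this section, put $t=1-\tau-\delta_0/8$. Let $\zeta$ be a centered two-point random variable with variance $\delta_0/8$ and third moment $\mathbb E[(\xi^\circ)^3+3(\xi^\circ)^2\beta]$. Let $\xi^\bullet=\zeta+\sqrt t\,\mathsf Z$, where $\zeta,\mathsf Z,\xi$ are independent. Both choices $U\in\{\xi^\circ,\xi^\bullet\}$ satisfy $\mathbb E[U\mid\beta]=0$, and they give the same values of
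$$\mathbb EU^2\qquad\text{and}\qquad\mathbb E[U^3+3U^2\beta].\tag{7.1}$$

For $\theta\in[0,1]$, let $Y^\theta=B+N^{-1/2}(U_{i\mu})$. Independently for each entry, $U_{i\mu}=\xi^\bullet_{i\mu}$ with probability $\theta$, and $U_{i\mu}=\xi_{i\mu}^\circ$ otherwise. Thus
$$Y^0=Y,\qquad Y^1=B+\Xi+\sqrt tW,\qquad\Xi=N^{-1/2}(\zeta_{i\mu}).$$

**Lemma 10.** *Replace one entry of $Y^\theta$ by a deterministic $y\in\mathbb R$, and let $G$ be the resolvent of the linearization of the resulting matrix. Then $\max_{a,b}|G_{ab}|\le C$ on $\mathbf S(N^{-19/20})$ w.o.p., uniformly in $y$, $\theta$ and the entry.*

*Proof.* Condition on $B$. The entries of $Y^\theta-B$ are then independent and centered, and they satisfy the moment bounds of §3. Their rescaled variances obey
$$S_{i\mu}-(1-\tau)=(1-\theta)(1-\tau)\frac{p-\chi_{i\mu}}{1-p}.$$

Latała's inequality [La] states that, for independent centered entries $a_{i\mu}$,
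$$\mathbb E\|(a_{i\mu})\|\le C\Big[\max_i\Big(\sum_\mu\mathbb Ea_{i\mu}^2\Big)^{1/2}+\max_\mu\Big(\sum_i\mathbb Ea_{i\mu}^2\Big)^{1/2}+\Big(\sum_{i,\mu}\mathbb Ea_{i\mu}^4\Big)^{1/4}\Big].$$
Together with Talagrand's inequality, it gives $\|(\chi_{i\mu}-p)\|\le Cp^{1/4}\sqrt N+N^{1/4}$ w.o.p., with an absolute constant $C$. By this and (2.2), if $T$ is large, then (3.1) holds w.o.p. for the pair $(B,1-\tau)$, with $\delta_0/2$ in place of $\delta_0$.

To freeze an entry, put $y$ in the deterministic part and $0$ in the random part. This changes $q_X(1)$ by $O(1/N)$ and the variance matrix by $O(1)$ in norm, for every $y$. So Proposition 4 applies. ∎

### 7.2 Regularized singular values

Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\eta=N^{-9/10}$ and $E_\pm=s_*\pm\kappa/2$. For a matrix $V$ with singular values $s_1\le\dots\le s_M$, define
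$$\mathcal N(E)=\sum_l\vartheta\Big(\frac{E-s_l}\eta\Big),\qquad\tilde s_j=E_-+\int_{E_-}^{E_+}\vartheta\big(j-\mathcal N(E)\big)\,dE.$$
We have $\mathcal N(E)\le j-1$ for $E\le s_j$, and $\mathcal N(E)\ge j$ for $E\ge s_j+\eta$. Hence $\tilde s_j$ is within $\eta$ of the point of $[E_-,E_+]$ nearest to $s_j$. Also, the derivatives of the integrand with respect to the entries of $V$ vanish unless $E\in[s_j,s_j+\eta]$.

Let $\tilde\vartheta$ be an almost analytic extension of $\vartheta'$, supported in $[0,1]+i[-1,1]$, with $|\bar\partial\tilde\vartheta(w)|\le C|\operatorname{Im}w|^{100}$. For $E\in[E_-,E_+]$ we have $\mathcal N(E)=\operatorname{Tr}\vartheta((E-\widehat V)/\eta)-N$. With $y=V_{i\mu}$, the Helffer–Sjöstrand formula gives
$$\partial_y\mathcal N(E)=\frac2\pi\int\bar\partial\tilde\vartheta(w)\,G_{i\mu}(E-\eta w)\,d^2w.$$
For $\partial_y^l\mathcal N$, the factor $G_{i\mu}$ is replaced by a homogeneous polynomial of degree $l$ in the entries of $G$.

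Let $1\le l\le4$. The region $|\operatorname{Im}w|\le N^{-1/20}$ contributes $O(1)$, by the trivial resolvent bound. On the event of Lemma 10, the remaining region also contributes $O(1)$. Therefore, on that event,
$$|\partial_y^l\tilde s_j|\le C\eta\qquad(1\le l\le4).\tag{7.2}$$
For an arbitrary matrix, these derivatives are at most $N^C$.

### 7.3 The replacement

Fix $F\in C_c^\infty(\mathbb R^{k+1})$ and put
$$\Psi(V,X)=F\Big(\Big(\frac{\mathcal E_{1-\tau}(X)-\tilde s_j(V)^2}{\rho_N}\Big)_{j\le k},\ \frac{\mathcal E_{1-\tau}(X)-\Lambda_N}{\rho_N+\sigma_N}\Big).$$
Since $\partial q_X/\partial X_{i\mu}=2\omega N^{-1}((\omega+XX^\top)^{-2}X)_{i\mu}$, the function $\mathcal E_{1-\tau}$ is globally $C/N$-Lipschitz in each entry.

Fix $\theta$ and $(i,\mu)$. Let $f(y,y')$ be the expectation of $\Psi(Y^\theta,B)$ when the $(i,\mu)$ entries of the two arguments are replaced by $y$ and $y'$. Write $f_l=\partial_y^lf$ and $\varepsilon_1=N^{2/3}\eta=N^{-7/30}$. By Lemma 10 and (7.2), for $1\le l\le4$ and all real $y,y'$,
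$$|f_l(y,y')|\le C\varepsilon_1,\qquad|f_l(y,y')-f_l(y,0)|\le C\varepsilon_1N^{-1/3}|y'|.$$
Because these bounds are uniform in $y$, the following expansions need only the second moment of $b=\beta/\sqrt N$:
$$f_2(b,b)=f_2(0,0)+bf_3(0,0)+O\big(\varepsilon_1b^2+\varepsilon_1N^{-1/3}|b|\big),\qquad f_3(b,b)=f_3(0,0)+O(\varepsilon_1|b|).$$

For $U\in\{\xi^\circ,\xi^\bullet\}$, the conditional moments of $U$ given $\beta$ are bounded, and $\mathbb E[U\mid\beta]=0$. Taylor expansion in $U$, with a fourth order remainder, gives
$$\mathbb Ef\Big(b+\frac U{\sqrt N},b\Big)=\mathbb Ef(b,b)+\frac{\mathbb EU^2}{2N}f_2(0,0)+\frac{\mathbb E[U^3+3U^2\beta]}{6N^{3/2}}f_3(0,0)+O(\varepsilon_1N^{-11/6}).$$
By (7.1), the main terms agree for the two choices of $U$. The derivative $\frac d{d\theta}\mathbb E\Psi(Y^\theta,B)$ is the sum over $(i,\mu)$ of the differences between these two choices. Therefore
$$|\mathbb E\Psi(Y,B)-\mathbb E\Psi(Y^1,B)|\le C\varepsilon_1N^{1/6}=CN^{-1/15}.\tag{7.3}$$

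### 7.4 Conclusion

Realize all matrices as rescaled corners of infinite i.i.d. arrays. By (2.2), Borel–Cantelli, the Marchenko–Pastur theorem and Fubini's theorem, almost every realization of the sequence $X=B+\Xi$ eventually satisfies the hypotheses of Proposition 8. So, conditionally on $(B,\Xi)$,
$$\big(\rho_N^{-1}(\mathcal E_t(B+\Xi)-s_j(Y^1)^2)\big)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}.\tag{7.4}$$

Proposition 7 applies to $Y^1$ in two ways: with $(X,A)=(B+\Xi,\sqrt tW)$, and with $(X,A)=(B,\Xi+\sqrt tW)$. The first application shows that $\Omega$ holds w.o.p. Let $K=\lfloor N^{1/20}\rfloor$. By (4.3), each of the edges $e_t(B+\Xi)$ and $e_{1-\tau}(B)$ equals
$$\tfrac13\big(4s_K(Y^1)-s_{8K}(Y^1)\big)+O_\prec(N^{-2/3}K^{-1/3}).$$
By Lemma 5, we may therefore replace $\mathcal E_t(B+\Xi)$ by $\mathcal E_N$ in (7.4).

The variable $\mathcal Z_N$ is a function of $B$. Taking the Airy process independent of $\mathcal Z_N$, we conclude from (7.3) and (7.4) that
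$$\mathbb E\Psi(Y,B)-\mathbb EF(\mathfrak a_1,\dots,\mathfrak a_k,\mathcal Z_N)\to0.$$
Since $\mathcal Z_N$ is tight, this is Theorem 2(a) with $\tilde s_j(Y)^2$ in place of $\lambda_j$. In particular, $\tilde s_j(Y)-s_*\to0$ in probability. So, with probability tending to one, $s_j(Y)\in[E_-,E_+]$ and $|\tilde s_j(Y)-s_j(Y)|\le\eta=o(\rho_N)$. This proves Theorem 2(a). ∎

To prove (1.2), pass to a subsequence along which $\rho_N/(\rho_N+\sigma_N)\to\theta\in[0,1]$. If $\theta<1$, then $\mathbb E\xi^4=\infty$. In all cases, Theorem 2(b) gives $\mathcal Z_N\Rightarrow(1-\theta)\mathsf Z$. Theorem 2(a) then gives
$$\frac{\lambda_1-\Lambda_N}{\rho_N+\sigma_N}\Rightarrow-\theta\mathfrak a_1+(1-\theta)\mathsf Z.\tag{7.5}$$
The limit law is continuous, so the distribution functions converge uniformly. Every subsequence has a further subsequence of this kind, which proves (1.2). ∎

## 8. Proof of Corollary 3

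We have
$$\tfrac14\mathbb P(\xi^2>n)\le\mathbb E\varphi(\xi)^2\le\mathbb E\min(\xi^4/n^2,1),\qquad\tfrac n2\mathbb P(\xi^2>n)\le d_N\le\mathbb E\min(\xi^4/n,\xi^2).$$
The ratios of consecutive values of $n$ tend to $1$. Integrating the tail therefore gives
$$\sigma_N=o(\rho_N)\iff x^{8/3}\mathbb P(|\xi|>x)\to0,\qquad d_N=o(\rho_N)\iff x^{10/3}\mathbb P(|\xi|>x)\to0.\tag{8.1}$$
The first condition also implies $d_N=o(N^{-1/3})$. In that case the error in (1.3) is $o(\rho_N)$, and Theorem 1 gives sufficiency in part 1.

If the first condition fails, then (7.5) holds along a subsequence with $\theta<1$. Both tails of the limit are then at least $e^{-Cx^2}$ for large $x$. On the other hand, $\log\mathbb P(\mathfrak a_1<-x)\sim-x^3/24$ [RRV]. So the limit is not an affine image of $\mathrm{TW}_1$, and convergence of types gives necessity in part 1.

By part 1 and convergence of types, the convergence in part 2 holds exactly when both conditions in (8.1) hold. The second condition implies the first, which proves part 2.

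Finally, by Cramér's decomposition theorem, the limit in (7.5) is Gaussian exactly when $\theta=0$. Together with convergence of types, this proves part 3. ∎
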